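# Rigidity and the crystalline period map

Claude

*Autonomous unpublished manuscript*

This article gives a short proof of the Fontaine–Jannsen conjecture for arbitrary algebraic varieties, in the form obtained by Beilinson [B2]. The first proofs came from almost étale extensions (Faltings [Fa]), vanishing cycles (Tsuji [Ts], and Yamashita [Y] for open varieties) and K-theory (Nizioł [N]). Later ones use $(\varphi,\Gamma)$-modules [CN] or perfectoid rings [BMS], [ČK], [DDY], and go further in the integral and analytic directions. The closest to ours, and the lightest in prerequisites, are [B2] and Bhatt's variant [Bh2].

Let $X$ be any variety over an algebraic closure $\bar K$ of a $p$-adic field. Beilinson defines $R\Gamma_{\rm crys}(X)$ by h-descent from semi-stable pairs. His Poincaré lemma identifies it, modulo $p^n$, with étale cohomology, and so produces a map
$$\rho_{\rm crys}:R\Gamma_{\rm crys}(X)\to R\Gamma_{\text{ét}}(X,\mathbb Z_p)\otimes A_{\rm crys}.$$
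The main theorem (3.1 below) says that this map is invertible over $B_{\rm crys}$ and gives the comparison predicted by Fontaine and Jannsen. We keep the map and change the proof.

The hard part of [B2] is an imported theorem: alterations kill higher coherent cohomology modulo $p$ ([Bh1], [B1] 4.3). Its proof fibres the scheme in stable curves, builds covers from their Jacobians, and extends these over the base using moduli of curves and semi-abelian schemes. We replace it by the following argument. A point of a proper $O_{\bar K}$-scheme $\mathcal X$ with values in an algebraically closed field $L$ pulls $H^b(\mathcal X,\mathcal O/p)$ back to the space of valuation rings of $L$. A trace shows that principal divisors on curves in $\mathcal X_L$ act by zero. Since $\mathrm{Pic}^0$ is divisible, all points act alike. So the geometric generic point acts as a constant point does, which for $b>0$ is by zero.

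There are three further savings. The Hyodo–Kato complex is defined so that its comparison maps are pullbacks, and no derived category of $F$-crystals is needed. The Hodge filtration is handled by extracting roots, without derived de Rham cohomology. Invertibility needs neither a simplicial computation for $\mathbb G_m$ nor Gysin maps.

Section 1 collects the background and constructs the Hyodo–Kato complex. Section 2 proves rigidity and the Poincaré lemma. Section 3 proves the comparison and deduces $C_{\rm pst}$, $C_{\rm st}$ and $C_{\rm crys}$. Besides standard algebraic geometry, we quote what already enters the formulation of the theorem: de Jong's alterations, Deligne's Hodge theory, and the log crystalline theory of Kato and Hyodo–Kato. No result of [B2] or [Bh1] is used.

The framework, including the use of the Cartier isomorphism, is Beilinson's. The rigidity method is Suslin's [Su], [SV]; I have not seen it applied to this problem. Other debts are noted where they occur.

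## 1. Log crystalline cohomology and the Hyodo–Kato complex

**1.1** *Models and pairs.* Let $k$ be a perfect field of characteristic $p$ and $K_0=W(k)[1/p]$. Let $\bar K$ be an algebraic closure of $K_0$, with ring of integers $\bar O$ and completion $\mathbb C_p$. The letter $K$ denotes a finite extension of $K_0$ in $\bar K$, and $W$ the Witt ring of its residue field. The rings $O_K$ and $\bar O$ carry their canonical log structures. A subscript $n$ on a ring or scheme means reduction modulo $p^n$. Differential forms are relative and logarithmic. Complexes live in derived $\infty$-categories, and their limits, tensor products and quotients by $p^n$ are derived.

A *model* is a fine, proper, log smooth $O_K$-scheme $Z$ with $Z_1$ of Cartier type. Models are stable under enlarging $K$. Put $\bar Z=Z\otimes\bar O$.

A *pair* $(V,\bar V)$ is a dense open embedding of a $\bar K$-variety in a reduced proper flat $\bar O$-scheme. It is an *ss-pair* if each connected component comes from some $(U,\bar U)$ over an $O_K$, with $\bar U$ regular, its closed fibre reduced, and $\bar U\smallsetminus U$ a normal crossings divisor. It is *strict* if the components of that divisor are regular.

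For an ss-pair, $\bar V$ is normal. With the log structure $\mathcal M$ of functions invertible on $V$, it equals $\bar Z$ for a model $Z$, and morphisms descend to models over a large $K$. So a contravariant functor on models extends to ss-pairs by taking the colimit over $K$.

By de Jong [dJ], every pair has an alteration which is a strict ss-pair. Consequently h-sheaves on $\bar K$-varieties are the same as sheaves on ss-pairs for the induced topology, in which alterations are coverings ([B1] 2.1–2.5).

**1.2** *Crystalline cohomology of a model.* A *base* is a $p$-complete, $p$-torsion-free ring $\Lambda$ with an integral log structure, a pd-ideal $I\ni p$, and a log map $\mathrm{Spec}\,\Lambda/I\to\mathrm{Spec}\,O_K/p$. We use only the bases of 3.3 and the following four.

- $O_K$, with $I=(p)$.
- $W^0$, which is $W$ with $I=(p)$ and the Teichmüller lift of the log structure of the closed point.
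- $A_{\rm crys}$, with $A_{\rm crys}/I=\bar O/p$ and the log structure generated by the elements $[x]$, $0\ne x\in O_{\mathbb C_p}^\flat$.
- The completed pd-envelope $S$ of $W[u]\to O_K/p$, $u\mapsto\pi$, where $\pi$ is a uniformizer. Its log structure is generated by $u$, and $\varphi(u)=u^p$. If $e$ is the absolute ramification index, $S$ consists of the series $\sum a_nu^n/\lfloor n/e\rfloor!$ with $a_n\to0$ in $W$.

Choosing a lift of $\pi$ to the log structure gives a map from $S$ to any of these bases.

Let $R\Gamma(Z/\Lambda)$ be the limit over $n$ of the log crystalline complexes of $Z\otimes\Lambda/I$ over $\Lambda_n$. We need two standard facts ([K1] 3.14, 4.12, 6.4; the filtration is as in [BO] 7.2, and [K2] covers log structures that are not fine).

(a) Let $J\subset I$ be a sub-pd-ideal and $Y$ a base change of $Z$ to $\Lambda_n/J$. Locally $Y$ has a log smooth lift $\tilde Y$ to $\Lambda_n$, and morphisms lift too. The crystalline cohomology of $Y/\Lambda_n$ with coefficients in the $r$-th divided power $\mathcal J^{[r]}$ of the pd-ideal is computed, compatibly with lifted morphisms, by
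$$J^{[r]}\mathcal O_{\tilde Y}\to J^{[r-1]}\Omega^1_{\tilde Y}\to J^{[r-2]}\Omega^2_{\tilde Y}\to\cdots.\tag{1.2.1}$$
For $r=0$ it depends only on $Y$ modulo $I$. In particular $R\Gamma(Z/O_K)=R\Gamma(Z,\Omega^\bullet)$.

(b) For $Y=Z\otimes\Lambda/I$, the $a$-th crystalline cohomology sheaf of $Y/\Lambda_1$ is $\Lambda_1\otimes_{\Lambda/I}\Omega^a_Y$. Here $\Lambda/I\to\Lambda_1$ raises a lift to the $p$-th power. This Cartier isomorphism is multiplicative and is given by $f\mapsto\tilde f^p$, $d\log m\mapsto d\log\tilde m$, so it is natural.

**Lemma.** *The complex $R\Gamma(Z/\Lambda)$ is perfect and commutes with change of base $\Lambda\to\Lambda'$.*

*Proof.* By (a), its reduction modulo $p^n$ is the cohomology over $\Lambda_n$. By (b), its reduction modulo $p$ has a natural finite filtration with graded pieces
$$\Lambda_1\otimes_{\Lambda/I}R\Gamma(Y,\Omega^a)[-a].\tag{1.2.2}$$
These are perfect and commute with change of base. Both properties lift to the $p$-complete complexes. ∎

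The ring $A_{\rm crys}/p^n$ is the universal log pd-thickening of $\bar O/p$ over $\mathbb Z/p^n$ ([F1], [K2]). So for an ss-pair $P$, the complex $R\Gamma_{\rm crys}(P):=R\Gamma(P/A_{\rm crys})$ is its absolute crystalline complex.

**1.3** *The theorem of Hyodo and Kato.* The complex $R\Gamma(Z/S)$ carries the Gauss–Manin operator $\nabla=\nabla_{u\partial_u}$, with $\nabla\varphi=p\varphi\nabla$. Let $\mathcal E$ be a finite locally free crystal on $O_K/p$. Filtering absolute forms by the multiples of $d\log u$ gives a triangle
$$R\Gamma_{\rm crys}(Z_1/\mathbb Z_p,\mathcal E)\to R\Gamma(Z/S)\otimes_S\mathcal E(S)\xrightarrow{\ \nabla\ }R\Gamma(Z/S)\otimes_S\mathcal E(S),\tag{1.3.1}$$
whose first arrow is pullback ([HK] §3, [K2] §4). If $\mathcal E$ has a Frobenius, the triangle is equivariant, with $p\varphi$ acting on the last term.

Put $D^i=H^i(Z/W^0)_{\mathbb Q}$. It has a monodromy operator $N_\pi$, the residue of $\nabla$ at $u=0$.

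**Theorem** ([HK] §3, 4.13, 5.2; [Ts] §4.4). *Frobenius is bijective on $D^i$, and $N_\pi$ is nilpotent. The specialization $H^i(Z/S)_{\mathbb Q}\to D^i$ has a $\varphi$-equivariant $W$-linear section $s$, which induces an isomorphism $S\otimes_WD^i\simeq H^i(Z/S)_{\mathbb Q}$.*

One has $\nabla s=sN_\pi$. Indeed, the difference $\delta$ vanishes at $u=0$ and satisfies $\delta=p^j\varphi^j\delta\varphi^{-j}$, so it vanishes there to infinite order.

**1.4** *The Hyodo–Kato complex.* For descent we need a version of this theorem that is functorial on complexes and free of $\pi$.

On a pd-thickening $T$ of $Z_1$, the section $p$ of the log structure has local lifts $\tilde p$, unique up to factors $w\in1+\mathcal J_T$. Define a crystal of algebras by
$$\mathcal L_T=\mathcal O_T[\ell_{\tilde p}],\qquad \ell_{w\tilde p}=\ell_{\tilde p}+\log w.$$
It is the union of the finite locally free crystals $\mathcal L_{\le j}$ of polynomials of degree $\le j$. Put $N=-\partial/\partial\ell$. The Frobenius pullback of $\mathcal L$ is the same construction for the section $p^p$, and $\ell_{\tilde p^p}\mapsto p\ell_{\tilde p}$ defines a Frobenius with $N\varphi=p\varphi N$.

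For a base $\Lambda$, let $\mathcal L(\Lambda)=\Lambda_{\mathbb Q}[\ell]$ be the rationalized value. Thus $\mathcal L(A_{\rm crys})=B^+_{\rm st}$, with $\ell_{[p^\flat]}=\log[p^\flat]$. (The other sign convention for $N$ changes it everywhere at once.) Set
$$R\Gamma_{\mathcal L}(Z)=\operatorname{colim}_jR\Gamma_{\rm crys}(Z_1/\mathbb Z_p,\mathcal L_{\le j})_{\mathbb Q},$$
$$R\Gamma_{\rm HK}(Z)=\lim\big(\cdots\xrightarrow{\varphi}R\Gamma_{\mathcal L}(Z)\xrightarrow{\varphi}R\Gamma_{\mathcal L}(Z)\big).$$
On the $j$-th term of the tower, $j\ge0$, let $W$ act through $\varphi^{-j}$ and let $N$ act as $p^jN$. Then $R\Gamma_{\rm HK}(Z)$ is a functorial $E_\infty$ algebra over $W_{\mathbb Q}$ with operators $\varphi$ and $N$. Projection to the $0$-th term, followed by pullback, gives
$$\iota_\Lambda:R\Gamma_{\rm HK}(Z)\otimes_{W}\mathcal L(\Lambda)\to R\Gamma(Z/\Lambda)\otimes_\Lambda\mathcal L(\Lambda).$$
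This map is natural in $Z$ and $\Lambda$. It commutes with $N$, and with $\varphi$ when $\Lambda$ has a Frobenius.

**Proposition.** *The map $\iota_\Lambda$ is a quasi-isomorphism.*

*Proof.* By the lemma in 1.2 we may take $\Lambda=S$. Write $p=[a]\pi^eg(\pi)$ with $g\in1+uW[u]$. Take $\tilde p=[a]u^eg$, and put $\lambda=(\ell_{\tilde p}-\log g)/e$. Then
$$\mathcal L(S)=S_{\mathbb Q}[\lambda],\qquad\nabla\lambda=1,\qquad\varphi\lambda=p\lambda.$$
Put $\tilde D^i=\exp(-\lambda N_\pi)D^i$. This space is horizontal, and $\varphi$ is bijective on it. By 1.3,
$$H^i(Z/S)\otimes_S\mathcal L(S)=\tilde D^i\otimes S_{\mathbb Q}[\lambda],\qquad\nabla=1\otimes\partial,\quad\partial=u\partial_u+\partial_\lambda.\tag{1.4.1}$$

The kernel of $\partial$ is $W_{\mathbb Q}$, as one sees on each power of $u$. We claim that its image contains $\varphi(S_{\mathbb Q}[\lambda])$. It clearly contains $W_{\mathbb Q}[\lambda]$. Let $f\in S$ have no constant term. Then $(u\partial_u)^{-i}\varphi(f)\in S_{\mathbb Q}$ for all $i$, because $\lfloor pn/e\rfloor!/\lfloor n/e\rfloor!$ is divisible by $p^{\lfloor n/e\rfloor}$, while $(pn)^i$ has valuation $O(\log n)$. The claim follows from
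$$\varphi(f)\lambda^j=\partial\sum_{i=0}^j(-1)^i\big((u\partial_u)^{-i-1}\varphi(f)\big)\,\partial_\lambda^i\lambda^j.$$

So (1.3.1) shows that $H^iR\Gamma_{\mathcal L}(Z)$ maps onto $\tilde D^i$ with kernel killed by $\varphi$. Passing to the limit gives $H^i_{\rm HK}(Z)=\tilde D^i$, and (1.4.1) finishes the proof. ∎

Take $\Lambda=W^0$ and set $\ell=0$ for the Teichmüller lift of $p$. This identifies $R\Gamma_{\rm HK}(Z)$ with the classical complex $R\Gamma(Z/W^0)_{\mathbb Q}$, and $N$ with $N_\pi/e$ on cohomology.

Take $\Lambda=O_K$ and set $\ell_p=0$. This gives $\iota_{\rm dR}:R\Gamma_{\rm HK}(Z)\otimes_WK\simeq R\Gamma(Z_K,\Omega^\bullet)$. On cohomology it is the classical Hyodo–Kato isomorphism for the branch $\log p=0$.

*Remark.* Rationally, $\mathcal L$ is the algebra of functions on the torsor of [B2] 1.15, which goes back to Kato's description of $B_{\rm st}$ [K2]. Adjoining a logarithm to an absolute complex is the device of Kim–Hain [KH], used in rigid cohomology by Ertl–Yamada [EY]. Here the limit over $\varphi$ takes the place of overconvergence.

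**1.5** *Passage to varieties.* On ss-pairs $P=(V,\bar V)$ we have the presheaves $R\Gamma_{\rm crys}$, $R\Gamma_{\rm HK}$ and $R\Gamma_{\rm dR}(P)=R\Gamma(\bar V_{\bar K},\Omega^\bullet)$, the last filtered by $F^r=R\Gamma(\bar V_{\bar K},\Omega^{\ge r})$. For a variety $X$, let $R\Gamma_?(X)$ be the h-cohomology of $X$ with coefficients in the sheafification. For a subvariety $Y$, let $H_?(X,Y)$ be the relative cohomology.

We use the following consequences of Deligne's theory ([D]; see [B1] 3.4).

- Constant torsion sheaves have the same étale and h-cohomology.
- $H_{\rm dR}$ is Deligne's de Rham cohomology with its Hodge filtration, and $R\Gamma_{\rm dR}(P)=R\Gamma_{\rm dR}(V)$.
- $H^i_{\rm dR}(X,Y)$ has the same dimension as its $\mathbb Q_p$-étale counterpart. Pullbacks, boundary maps and Künneth maps are strict for $F$.

Sheafification and h-cohomology commute with flat extension of scalars, so 1.4 gives
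$$\begin{aligned}\iota_{\rm crys}&:R\Gamma_{\rm HK}(X)\otimes_{K_0^{\rm nr}}B^+_{\rm st}\simeq R\Gamma_{\rm crys}(X)\otimes_{A_{\rm crys}}B^+_{\rm st},\\ \iota_{\rm dR}&:R\Gamma_{\rm HK}(X)\otimes_{K_0^{\rm nr}}\bar K\simeq R\Gamma_{\rm dR}(X).\end{aligned}\tag{1.5.1}$$
The second shows that $R\Gamma_{\rm HK}(P)=R\Gamma_{\rm HK}(V)$. The group $\mathrm{Gal}(\bar K/K_0)$ acts on all these constructions by transport of structure.

## 2. Rigidity and the Poincaré lemma

**2.1** *Spaces of valuations.* For a subring $A$ of a field $E$, let $\mathfrak R(E/A)$ be the Riemann–Zariski space of valuation rings $O_v\supset A$ with fraction field $E$. Its topology is generated by the sets $\{v:f\in O_v\}$, $f\in E$. Its structure sheaf $\mathcal O\subset E$ has stalks $O_v$. Write $\mathfrak R(E)=\mathfrak R(E/\bar O)$.

By the valuative criterion, an $E$-point of a proper $A$-scheme $\mathcal X$ gives a map of locally ringed spaces $\mathfrak R(E/A)\to\mathcal X$. The space $\mathfrak R(E/A)$ is the cofiltered limit of the integral proper $A$-schemes equipped with a dominant $E$-point. Cohomology turns cofiltered limits of spectral spaces, along spectral maps, into colimits ([St] Tag 0A37).

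A field extension $E\subset E'$ gives a map $q:\mathfrak R(E')\to\mathfrak R(E)$. By the same continuity,
$$(Rq_*\mathcal O)_v=R\Gamma(\mathfrak R(E'/O_v),\mathcal O).\tag{2.1.1}$$
Suppose $E'/E$ is finite. The integral closure of $O_v$ in $E'$ is a Prüfer domain, so its spectrum is $\mathfrak R(E'/O_v)$. Hence $Rq_*\mathcal O=q_*\mathcal O$, and the field trace defines a map of sheaves $\mathrm{Tr}:q_*\mathcal O\to\mathcal O$.

**2.2** *The projective line.* Let $L\supset\bar K$ be an algebraically closed field.

**Proposition.** *Pullback identifies $H^*(\mathfrak R(L),\mathcal O/p)$ with $H^*(\mathfrak R(L(z)),\mathcal O/p)$.*

*Proof.* By (2.1.1) it suffices to show that $R\Gamma(\mathfrak R(L(z)/A),\mathcal O)=A$ for every valuation ring $A$ of $L$. We exhibit this space as a limit of the classical trees of lines.

Take nonempty finite sets $\Sigma\subset L$ and $\Delta\subset L^\times$ such that $\Delta$ contains all differences of distinct elements of $\Sigma$. Embed $\mathbb P^1_L$ in $(\mathbb P^1_A)^{\Sigma\times\Delta}$ by the coordinates $(z-a)/b$, and let $\mathcal P$ be the closure. These schemes form a cofiltered system. They are integral, projective and flat over $A$, hence finitely presented ([St] Tag 053E).

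(a) *The local rings of $\mathcal P$.* Let $v\in\mathfrak R(L(z)/A)$, written as an absolute value $|\cdot|$. Put $A'=O_v\cap L$, a localization of $A$. The local ring $Q$ of $\mathcal P$ at the centre of $v$ is the smallest local $A'$-algebra dominated by $O_v$ that contains each coordinate or its inverse.

Choose $a\in\Sigma$ with $|z-a|$ minimal. Choose $b\in\Delta$ smallest with $|b|\ge|z-a|$, and $b'\in\Delta$ largest with $|b'|<|z-a|$. Put
$$x=(z-a)/b,\qquad y=b'/(z-a),$$
omitting $x$ or $y$ if $b$ or $b'$ does not exist. Let $Q'\subset Q$ be the localization of $A'[x,y]$ at the centre of $v$.

For every $b''\in\Delta$, either $(z-a)/b''\in A'x$ or $b''/(z-a)\in A'y$. So for $a'\ne a$ in $\Sigma$, one of the summands in $z-a'=(z-a)+(a-a')$ divides the other in $Q'$. By minimality, $|z-a'|=\max(|z-a|,|a-a'|)$. Therefore
$$z-a'\ \text{ is a unit of }Q'\text{ times either }z-a\text{ or }a-a'.\tag{2.2.1}$$
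Thus $Q'$ contains each coordinate or its inverse, and $Q=Q'$.

(b) *One has $R\Gamma(\mathcal P,\mathcal O)=A$.* The ring $A'[x,y]$ is $A'[X,Y]/(XY-b'/b)$ or a polynomial ring in one variable. Every point of $\mathcal P$ is a centre, so the fibres of $\mathcal P$ are reduced. The closed fibre is connected by Zariski's theorem, since $\Gamma(\mathcal P,\mathcal O)=A$. It is a curve over an algebraically closed field, with $\chi(\mathcal O)=1$ by flatness. So it has $h^0=1$ and $h^1=0$. Now apply Nakayama's lemma to the perfect complex $R\Gamma(\mathcal P,\mathcal O)$.

(c) *One has $\mathfrak R(L(z)/A)=\lim\mathcal P$.* Fix $v$ and $f\in L(z)^\times$, and let $\Sigma$ contain the finite zeros and poles of $f$. By (2.2.1), $f$ is a unit of $Q$ times $\alpha(z-a)^j$, with $\alpha\in L^\times$ and $j\in\mathbb Z$. If $j=0$, then $f$ or $f^{-1}$ lies in $Q$. Otherwise $\alpha(z-a)^j=((z-a)/\beta)^j$ for some $\beta\in L^\times$, and the same holds once $\beta$ is added to $\Delta$.

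So the union of the rings $Q$ is a valuation ring dominated by $O_v$, that is, $O_v$ itself. Every local ring of $\lim\mathcal P$ is dominated by some $O_v$. Hence the two spaces have the same points and stalks. The sets $\{f\in\mathcal O\}$ are open in both, so they have the same topology. Continuity and (b) finish the proof. ∎

*Remark.* Analytic relatives of this proposition are due to Bartenwerfer and van der Put. Merici, Rülling and Saito [MRS] use them to construct homotopy invariant lattices in coherent cohomology.

**2.3** *Rigidity.* We keep the field $L$.

**Theorem.** *Let $\mathcal X$ be an integral proper flat $\bar O$-scheme. The map*
$$x^*:H^*(\mathcal X,\mathcal O/p)\to H^*(\mathfrak R(L),\mathcal O/p)$$
*does not depend on the point $x\in\mathcal X(L)$.*

*Proof.* The variety $\mathcal X_L$ is irreducible, so any two of its $L$-points lie in the image of a map $h:C\to\mathcal X_L$ from a smooth connected projective curve. Put $E=L(C)$.

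A point $c\in C(L)$ defines a map of locally ringed spaces $s_c:\mathfrak R(L)\to\mathfrak R(E)$. It sends $O_v$ to the composite valuation ring $\{f\in\mathcal O_{C,c}:f(c)\in O_v\}$, and acts on functions by $f\mapsto f(c)$. The generic point of $C$ gives a map $\mathfrak R(E)\to\mathcal X$. By separatedness, its composite with $s_c$ is the map defined by $h(c)$. So it suffices to show that, for $\eta\in H^*(\mathfrak R(E),\mathcal O/p)$, the class $s_c^*\eta$ is independent of $c$.

For $C=\mathbb P^1$ this follows from 2.2, since every $s_c$ is a section of $\mathfrak R(L(z))\to\mathfrak R(L)$.

In general, take a nonconstant $g:C\to\mathbb P^1$, with induced map $q:\mathfrak R(E)\to\mathfrak R(L(z))$. Let $a\in\mathbb P^1(L)$, and let $e_c$ be the ramification indices. If $f\in E$ is regular above $a$, then
$$(\mathrm{Tr}f)(a)=\sum_{g(c)=a}e_cf(c).$$
Since $qs_c=s_a$, this is an equality of two maps of sheaves $q_*\mathcal O\to s_{a*}\mathcal O$. Reduce modulo $p$ and take cohomology, using $Rq_*\mathcal O=q_*\mathcal O$. We get
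$$s_a^*\mathrm{Tr}(\eta)=\sum_{g(c)=a}e_cs_c^*\eta.$$
The left side is the same for $a=0$ and $a=\infty$. So the homomorphism $c\mapsto s_c^*\eta$ on divisors factors through $\mathrm{Pic}(C)$. Its target is killed by $p$, and $\mathrm{Pic}^0(C)$ is divisible. Hence it vanishes on $\mathrm{Pic}^0(C)$. ∎

**2.4** *Alterations.* Let $P=(V,\bar V)$ be a connected ss-pair. Alterations below are by ss-pairs.

**Corollary.** *(i) A class in $H^b(\bar V,\mathcal O/p)$ becomes zero on some alteration if $b>0$, and becomes a constant from $\bar O/p$ if $b=0$.*

*(ii) For every $n$ there is an alteration $f:P'\to P$ such that $f^*\Omega^1_P\to\Omega^1_{P'}$ vanishes modulo $p^n$.*

*Proof.* (i) Let $L$ be an algebraic closure of the function field of $V$, and $x\in\bar V(L)$ the generic point. Choose $y\in\bar V(\bar O)$. Then $x^*=y^*$ by rigidity, and $y^*$ factors through $H^b(\mathrm{Spec}\,\bar O,\mathcal O/p)$. So the assertion holds on $\mathfrak R(L)$. By continuity it holds on some integral scheme that is proper, surjective and generically finite over $\bar V$. Dominate that scheme by an ss-pair.

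(ii) (Cf. [Bh2] §10.) We may assume $P$ strict. On each member of a finite Zariski covering, $\Omega^1$ is generated by finitely many forms $d\log m$, $m\in\mathcal M$. Take an alteration whose function fields contain a $p^n$-th root $m'$ of each $m$. By normality, $m'$ is a section of the log structure wherever $m$ is. Then $d\log m=p^nd\log m'$. ∎

**2.5** *The Poincaré lemma.* Let $\Lambda$ be a base under $A_{\rm crys}$ with $\Lambda/I=\bar O/p$. Define $R\Gamma(X/\Lambda)$ from $P\mapsto R\Gamma(P/\Lambda)$ as in 1.5.

**Theorem.** *The h-sheafification of $P\mapsto R\Gamma(P/\Lambda)/p^n$ is the constant sheaf $\Lambda_n$.*

*Proof.* It suffices to show that the unit map is a quasi-isomorphism for $n=1$. By 2.4, the presheaf $P\mapsto R\Gamma(\bar V_1,\Omega^a)$ sheafifies to $\bar O/p$ for $a=0$, and to zero for $a>0$. Sheafification commutes with $\Lambda_1\otimes_{\bar O/p}-$, so the filtration (1.2.2) gives the result. ∎

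As $R\Gamma_{\text{ét}}(X,\mathbb Z_p)$ is perfect, we obtain a map of $E_\infty$ algebras, natural in $X$ and $\Lambda$:
$$\rho_\Lambda:R\Gamma(X/\Lambda)\to\lim_nR\Gamma(X_{\rm h},\Lambda_n)=R\Gamma_{\text{ét}}(X,\mathbb Z_p)\otimes\Lambda.\tag{2.5.1}$$

## 3. The comparison theorem

**3.1** *Statement.* For $\Lambda=A_{\rm crys}$, (2.5.1) is Beilinson's period map $\rho_{\rm crys}$. Composing it with $\iota_{\rm crys}$ gives
$$\rho_{\rm HK}:R\Gamma_{\rm HK}(X)\otimes_{K_0^{\rm nr}}B^+_{\rm st}\to R\Gamma_{\text{ét}}(X,\mathbb Q_p)\otimes B^+_{\rm st}.$$
By construction it respects products, $\varphi$, $N$ and the Galois action. Map $B^+_{\rm st}$ to $B^+_{\rm dR}$ by $\log[p^\flat]\mapsto\log([p^\flat]/p)$. Using $\iota_{\rm dR}$, we obtain
$$\rho_{\rm dR}:R\Gamma_{\rm dR}(X)\otimes_{\bar K}B^+_{\rm dR}\to R\Gamma_{\text{ét}}(X,\mathbb Q_p)\otimes B^+_{\rm dR}.$$

**Theorem.** *For every variety $X$ over $\bar K$, these maps induce quasi-isomorphisms*
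$$R\Gamma_{\rm crys}(X)\otimes_{A_{\rm crys}}B_{\rm crys}\simeq R\Gamma_{\text{ét}}(X,\mathbb Q_p)\otimes B_{\rm crys},$$
$$R\Gamma_{\rm HK}(X)\otimes_{K_0^{\rm nr}}B_{\rm st}\simeq R\Gamma_{\text{ét}}(X,\mathbb Q_p)\otimes B_{\rm st},$$
*and a filtered isomorphism $H^*_{\rm dR}(X)\otimes_{\bar K}B_{\rm dR}\simeq H^*_{\text{ét}}(X,\mathbb Q_p)\otimes B_{\rm dR}$.*

The proof is in 3.4, after two lemmas.

**3.2** *The first Chern class.* Fix a generator $\epsilon=(\epsilon_n)$ of $\mathbb Z_p(1)$, use it to trivialize Tate twists, and put $t=\log[\epsilon]$.

**Lemma.** *For a line bundle $\mathcal E$ on $X$, the class $c_1(\mathcal E)\otimes t\in H^2_{\text{ét}}(X,\mathbb Z_p)\otimes A_{\rm crys}$ lies in the image of $\rho_{\rm crys}$.*

*Proof.* (Cf. [Bh2] §10.) On a pd-thickening of $\bar V_1$, the sheaf $\mathcal M^{\rm gp}$ is an extension of $\mathcal M^{\rm gp}_{\bar V_1}$ by $1+\mathcal J$. Push it out by $\log:1+\mathcal J\to\mathcal O$. Since $\Gamma(\bar V,\mathcal M^{\rm gp})=\mathbb G_m(V)$, we get a map of presheaves $\gamma:\mathbb G_m[-1]\to R\Gamma_{\rm crys}$.

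Sheafify and reduce modulo $p^n$. By the Kummer sequence and 2.5, the result is a map of constant sheaves $\mu_{p^n}\to A_{\rm crys}/p^n$. So it can be computed on $\mathrm{Spec}\,\bar K$. There it is, up to a universal sign, the connecting map for multiplication by $p^n$ on our extension: lift the root of unity, raise it to the power $p^n$, and take the logarithm. As $\epsilon_n$ lifts to $[\epsilon^{1/p^n}]$, its image is $\pm t$. Hence $\rho_{\rm crys}\gamma(\mathcal E)=\pm c_1(\mathcal E)\otimes t$. ∎

**3.3** *The Hodge filtration.*

**Lemma.** *The map $\rho_{\rm dR}$ sends $F^rH_{\rm dR}(X,Y)$ into $H_{\text{ét}}(X,Y)\otimes F^rB^+_{\rm dR}$.*

*Proof.* We may assume $r\ge1$. Put $B=B^+_{\rm dR}/F^r$, and let $\xi$ generate the kernel of $\theta:A_{\rm inf}\to O_{\mathbb C_p}$. For $s\ge0$ put
$$\Lambda^{(s)}=\sum_{0\le j<r}A_{\rm inf}\cdot\frac{(\xi/p^s)^j}{j!}\ \subset B.$$
This is a $p$-complete ring with $\Lambda^{(s)}_{\mathbb Q}=B$. The kernel $J$ of $\theta$ on it is a pd-ideal with $J^{[r]}=0$. Take $I=J+(p)$, and the log structure given by the unit multiples of the elements $[x]$, $x\ne0$. Then $\Lambda^{(s)}$ is a base as in 2.5.

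The union of these rings is $\theta^{-1}(O_{\mathbb C_p})$. So, given $K$, the ring $\Lambda^{(s)}$ contains $O_K$ and the unit $\pi/[\pi^\flat]$ for large $s$. The inclusion $O_K\subset\Lambda^{(s)}$ is then a map of bases. Taking colimits over $K$ and $s$, we get natural $\bar K$-linear maps
$$R\Gamma_{\rm dR}(X)\to\operatorname{colim}_sR\Gamma(X/\Lambda^{(s)})_{\mathbb Q}\xrightarrow{(2.5.1)}R\Gamma_{\text{ét}}(X,\mathbb Q_p)\otimes B.\tag{3.3.1}$$

On cohomology the composite is $\rho_{\rm dR}$ modulo $F^r$. It suffices to check this on $H_{\rm HK}$, which spans $H_{\rm dR}$. By naturality of $\iota_\Lambda$ for the two maps $O_K\to\Lambda^{(s)}\leftarrow A_{\rm crys}$, both sides there are obtained by applying $\iota_{\Lambda^{(s)}}$, setting $\ell_p=0$, and applying $\rho_{\Lambda^{(s)}}$.

Fix $\Lambda=\Lambda^{(s)}$ and put $\Phi_n(P)=R\Gamma_{\rm crys}(\bar V_n/\Lambda_n,\mathcal J^{[r]})$. By (1.2.1), the analogous complex for $Z_n$ over $O_K/p^n$ is $R\Gamma(Z_n,\Omega^{\ge r})$. So pullback maps $R\Gamma(Z,\Omega^{\ge r})$ to $R\Gamma(P/\Lambda)$ through $\lim\Phi_n(P)$. It is therefore enough to show that each $\Phi_n$ sheafifies to zero. Then (3.3.1), restricted to $F^r$, factors naturally through zero, and this covers relative cohomology as well.

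Let $f$ be an alteration as in 2.4(ii). A local lift of $f$ to $\Lambda_n$ sends $\Omega^1$ into $J\Omega^1$. Since $J^r=0$, a composite of $r$ such lifts kills all forms of positive degree. The term of degree zero in (1.2.1) is already zero. So a composite of $r$ such alterations acts by zero on the cohomology sheaves of (1.2.1). The local-to-global spectral sequence now shows that $\Phi_n$ sheafifies to zero. ∎

**3.4** *Proof of the theorem.* Since $B_{\rm st}$ is free over $B_{\rm crys}$, the first assertion is equivalent to the second by (1.5.1).

Call $(X,Y)$ *good* if two maps are bijective on its cohomology: $\rho_{\rm HK}$ over $B_{\rm st}$, and $\mathrm{gr}\,\rho_{\rm dR}$ over $\mathrm{gr}\,B_{\rm dR}=\mathbb C_p[t^{\pm1}]$. The latter is defined by 3.3. We must show that every $X=(X,\emptyset)$ is good. By $\iota_{\rm dR}$ and the strictness recalled in 1.5, goodness satisfies two-out-of-three for triples. For the same reason it is invariant under proper and étale excision, and is preserved by product with a good variety.

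(a) *Smooth projective varieties are good.* This is the duality argument of Fontaine–Messing [FM]. Let $X$ be connected of dimension $d$, with an ample line bundle $\mathcal E$. The groups of degree $2d$ have rank one, and $c_1(\mathcal E)^d$ generates $H^{2d}_{\text{ét}}(X,\mathbb Q_p)$. By 3.2, $c_1(\mathcal E)^d\otimes t^d$ lies in the image of $\rho_{\rm crys}$. So $\rho_{\rm HK}$ is bijective over $B_{\rm st}$ in degree $2d$.

Likewise the image of $H^{2d}_{\rm dR}\otimes B^+_{\rm dR}$ contains $H^{2d}_{\text{ét}}\otimes t^dB^+_{\rm dR}$. By 3.3 it is no larger, as $H^{2d}_{\rm dR}$ has its only jump at $d$. So $\mathrm{gr}\,\rho_{\rm dR}$ is also bijective in degree $2d$.

Each of the two maps is multiplicative, and its source has a perfect cup product pairing, by Poincaré or Serre duality. So it is split injective in every degree. Source and target are free of the same finite rank, so it is bijective.

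It follows that $(\mathbb A^m,\mathbb A^m\smallsetminus0)$ is good, since its cohomology is $H^{2m}(\mathbb P^m)$.

We now argue by induction on $d$, assuming that all varieties of dimension $<d$ are good.

(b) *If $X$ is smooth of pure dimension $d$ and $T\subset X$ is closed of dimension $<d$, then $(X,X\smallsetminus T)$ is good.* Use noetherian induction on $T$. Choose an open $X'\subset X$ with $Y=X'\cap T$ nonempty, and an étale map $X'\to\mathbb A^{d-m}\times\mathbb A^m$ under which $Y$ is the preimage of $\mathbb A^{d-m}\times0$. By excision and the case of $T\smallsetminus Y$, it suffices to treat $(X',X'\smallsetminus Y)$.

Following [MV], remove from $X'\times_{\mathbb A^d}(Y\times\mathbb A^m)$ the complement of the diagonal in $Y\times_{\mathbb A^{d-m}}Y$. What remains is an étale neighbourhood of $Y$ both in $X'$ and in $Y\times\mathbb A^m$. Excision reduces us to $Y\times(\mathbb A^m,\mathbb A^m\smallsetminus0)$, which is good because $\dim Y<d$.

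(c) *Every $X$ of dimension $d$ is good.* By Chow's lemma and resolution, there is a proper map $X'\to X$, with $X'$ open in a smooth projective variety of pure dimension $d$, which is an isomorphism outside a closed $T\subset X$. We may arrange that $T$ and its preimage $T'$ have dimension $<d$. Now $X'$ is good by (a) and (b), so $(X',T')$ is good. By excision $(X,T)$ is good, and hence so is $X$. ∎

**3.5** *The conjectures of* [F2] §6. The deductions follow [B2].

(i) $C_{\rm pst}$. Let $X$ be defined over $K$. Compute $H^i_{\rm HK}(X)$ from an h-hypercovering by ss-pairs. Its $(i+1)$-truncation descends to models $Z_\bullet$ over a finite extension $K'$. Then $H^i_{\rm HK}(X)=H^i_{\rm HK}(Z_\bullet)\otimes K_0^{\rm nr}$, and $\mathrm{Gal}(\bar K/K')$ fixes the first factor. The elements of $B_{\rm st}$ with open stabilizer form $K_0^{\rm nr}$ ([F1] 4.2.4). So the theorem identifies $H^i_{\rm HK}(X)$ with $D_{\rm pst}(H^i_{\text{ét}}(X,\mathbb Q_p))$, together with $\varphi$, $N$, the Galois action and the filtration.

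(ii) $C_{\rm st}$. Let $Z$ be a model, and $j:X\hookrightarrow Z_{\bar K}$ the locus where the log structure is trivial. Assume that $\mathcal M^{\rm gp}/\mathcal O^\times$ is torsion-free on $Z_{\bar K}$, as it is for semi-stable $Z$. An h-hypercovering of the pair $(X,\bar Z)$ by ss-pairs gives a canonical map
$$R\Gamma_{\rm HK}(Z)\otimes_WK_0^{\rm nr}\to R\Gamma_{\rm HK}(X).$$
Under $\iota_{\rm dR}$ it becomes the map induced by $\Omega^\bullet_{Z_{\bar K}}\to j_*\Omega^\bullet_X$. That is a quasi-isomorphism, by Deligne in the semi-stable case and by Ogus in general (see the remark below). Hence
$$H^i(Z/W^0)\otimes_WB_{\rm st}\simeq H^i_{\text{ét}}(X,\mathbb Q_p)\otimes B_{\rm st}.$$

(iii) $C_{\rm crys}$. Suppose in (ii) that the log special fibre is pulled back from a log scheme $Y_0$ over the residue field with trivial log structure. This holds for good reduction. Then $H^i(Z/W^0)=H^i_{\rm crys}(Y_0/W)$, and $N=0$ on it. Taking the kernel of $N$ gives $H^i_{\rm crys}(Y_0/W)\otimes_WB_{\rm crys}\simeq H^i_{\text{ét}}(X,\mathbb Q_p)\otimes B_{\rm crys}$.

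*Remark.* Here is a proof of the statement used in (ii). By [K1] 3.5 we may work on a scheme étale over $\mathrm{Spec}\,\bar K[M]$, with $M$ a fine monoid. The module $\bar K[M^{\rm gp}]/\bar K[M]$ is a union of successive extensions of monomial modules $\bar K[\nu+F]$, where $F$ is a face of $M$ and $\nu+F$ misses $M$. In particular $\nu\notin F^{\rm gp}$. If the piece is nonzero on our scheme, then $M^{\rm gp}/F^{\rm gp}$ is torsion-free, so some $\chi:M^{\rm gp}\to\mathbb Z$ kills $F$ but not $\nu$. The log vector field $\chi$ acts on the de Rham complex of this piece as the scalar $\chi(\nu)\neq0$. By Cartan's homotopy formula that complex is acyclic.

## Index of notation

$\bar O$, $W$, $\bar Z$, model, ss-pair 1.1; base, $W^0$, $S$, $R\Gamma(Z/\Lambda)$ 1.2; $\nabla$, $D^i$, $N_\pi$ 1.3; $\mathcal L$, $\ell_{\tilde p}$, $R\Gamma_{\rm HK}$, $\iota_\Lambda$, $\iota_{\rm dR}$ 1.4; $R\Gamma_?(X)$, $\iota_{\rm crys}$ 1.5; $\mathfrak R$ 2.1; $\rho_\Lambda$ 2.5; $\rho_{\rm crys}$, $\rho_{\rm HK}$, $\rho_{\rm dR}$ 3.1; $\Lambda^{(s)}$ 3.3.
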